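\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.125in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Kb}{\overline{\mathcal{K}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lb}{\overline{L}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\im}{Im}

\title[Algebraic hulls and rigidity of CR immersions]{Algebraic hulls and the rigidity of CR immersions into spheres}
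\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32V30, 32H35, 32V40, 12H05}

\begin{document}

\begin{abstract}
We prove that a CR immersion of a connected strictly pseudoconvex manifold of dimension $2n+1$ into $\Sp^{2N+1}$ is unique up to automorphisms of the sphere whenever $N<2n$. This range is sharp. It was known for spherical sources, while for general ones the theorem of Ebenfelt, Huang, and Zaitsev requires $N<3n/2$. We also prove that, in all dimensions and codimensions, any two CR immersions of one manifold into spheres are algebraic functions of each other, although the manifold need not be algebraic or even real-analytic. In particular, a CR submanifold of a sphere that lies in no complex algebraic hypersurface is rigid, whatever its codimension. The proofs combine a transcendence inequality for CR functions with the CR Ahlfors derivative of Lamel and Son.
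\end{abstract}
\maketitle

\section{Introduction}

The goal of this paper is to understand how far a CR immersion into a sphere is determined by the CR structure of its source. Throughout, $M$ is a connected strictly pseudoconvex CR manifold of dimension $2n+1\geq3$, manifolds and maps are of class $C^\infty$, and $\Sp^{2N+1}$ is the unit sphere of $\C^{N+1}$. Two CR immersions of $M$ into $\Sp^{2N+1}$ are \emph{equivalent} if they differ by a CR automorphism of the sphere. An immersion is \emph{rigid} if all CR immersions of $M$ into the same sphere are equivalent to it. Lamel and Son \cite{LS} attached to each immersion $F$ a tensor, the CR Ahlfors derivative, which depends only on the equivalence class of $F$, and used it to tell classes apart. We shall use it to show that there is often just one class. We write $\A(F)$ for the Hermitian part of this tensor, taken with respect to a fixed contact form on $M$.

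When $M$ is a piece of a sphere, the range of rigidity is known exactly. It is $N<2n$, by work of Webster \cite{W}, Faran \cite{Fa86}, and Huang \cite{H99}, and the Whitney map shows that rigidity fails for $N=2n$. Maps between spheres beyond this range remain under active study; see, e.g., \cite{HSY,HYY} and their references. For general $M$, Webster \cite{W} proved rigidity when $N=n+1$ and $n\geq3$, and Ebenfelt, Huang, and Zaitsev \cite{EHZ} proved it when $N<3n/2$. In the first case left out, $n=2$ and $N=3$, Ebenfelt and Minor \cite{EM} showed that there are at most two classes. As far as we know, rigidity for general $M$ has been open throughout the range $3n/2\leq N<2n$.

We settle this range, and show that the dimension which governs rigidity is an algebraic one that may be much larger than $n$.

\begin{definition}
For a CR map $H\colon M\to\C^k$, let $Z(H)$ be the smallest complex algebraic subset of $\C^k$ containing $H(M)$. For a CR immersion $F\colon M\to\Sp^{2N+1}$, put
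\[
m(F)=\dim_\C Z(F)-1 .
\]
\end{definition}

Thus $m(F)+1$ is the transcendence degree of the field generated by the components of $F$, and $n\leq m(F)\leq N$. By a \emph{totally geodesic embedding} of spheres we mean the map $u\mapsto(u,0)$ followed by an automorphism of the target. Our first result is the following.

\begin{theorem}\label{t:rigid}
Let $F\colon M\to\Sp^{2N+1}$ and $G\colon M\to\Sp^{2N'+1}$ be CR immersions. If
\[
N\leq N'<2\,m(F),
\]
then $G=\phi\circ F$ for a totally geodesic embedding $\phi$. In particular, every CR immersion $M\to\Sp^{2N+1}$ with $N<2n$ is rigid.
\end{theorem}

The bound is sharp for all values of $n$ and $m(F)$; see Example~\ref{x:sharp}. Our second result has no restriction on the dimensions. It says that any two immersions factor locally through one real algebraic hypersurface.

\begin{theorem}\label{t:hull}
Let $F\colon M\to\Sp^{2N+1}$ and $G\colon M\to\Sp^{2N'+1}$ be CR immersions. Let $Z=Z(F,G)\subset\C^{N+1}\times\C^{N'+1}$, and let $\pi,\pi'$ be the projections of $Z$ to the two factors.
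\begin{enumerate}[\rm(i)]
\item Near each point of $(F,G)(M)$ at which $Z$ is smooth, the equations $\|\pi\|=1$ and $\|\pi'\|=1$ define the same real hypersurface $\Sigma$ of $Z$. It is strictly pseudoconvex, and $\pi$ and $\pi'$ are holomorphic immersions near it.
\item We have $m(F)=m(G)=\dim_\C Z-1$. Thus the components of $G$ are algebraic over the field generated by those of $F$, and conversely.
\end{enumerate}
\end{theorem}

We call $\Sigma$ an \emph{algebraic hull} of $M$. Its CR dimension is $m(F)$, which by (ii) is an invariant of $M$. For a typical CR submanifold of a sphere, the hull is a piece of that sphere, and we obtain a description of all its immersions.

\begin{corollary}\label{c:dense}
Let $F\colon M\to\Sp^{2N+1}$ be a CR immersion whose image lies in no complex algebraic hypersurface of $\C^{N+1}$.
\begin{enumerate}[\rm(i)]
\item The CR immersions $G\colon M\to\Sp^{2N'+1}$ are exactly the maps $R\circ F$, where $R\colon\Sp^{2N+1}\to\Sp^{2N'+1}$ is a nonconstant rational sphere map.
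\item $F$ is rigid, and $M$ admits no CR immersion into a sphere of smaller dimension.
\item If $n\geq2$, then $\A(G)\geq\A(F)$ for every $G$ as in {\rm(i)}. Equality holds identically if and only if $G=\phi\circ F$ for a totally geodesic embedding $\phi$.
\end{enumerate}
\end{corollary}

For instance, a three-dimensional CR submanifold of $\Sp^5$ is rigid unless it lies on a complex algebraic surface. Part (iii) extends to these sources the characterization of linear sphere maps in \cite{LS}.

Theorem~\ref{t:hull} rests on a general fact about CR functions. Apart from the relations that hold among the functions themselves and their complex conjugates, they can satisfy at most one independent real algebraic relation.

\begin{theorem}\label{t:trans}
Suppose that $M$ is locally embeddable in $\C^{n+1}$, and let $H\colon M\to\C^k$ be a CR map. If $H$ sends a nonempty open subset of $M$ into a semialgebraic set $S$, then
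\[
\dim_{\mathbb R}S\geq2\dim_\C Z(H)-1 .
\]
\end{theorem}

\begin{remark}
When $M$ is real algebraic, Theorem~\ref{t:hull} amounts to Huang's algebraicity theorem \cite{H94}. In that case statements close to Theorem~\ref{t:trans} underlie the partial algebraicity theorems of Coupet--Meylan--Sukhov \cite{CMS} and Merker \cite{Me}; see also Zaitsev \cite{Z99}. Those results use the algebraicity of the Segre varieties of the source, which is not available here. Our proof uses Lie derivatives of K\"ahler differentials, a method that comes from Ax \cite{Ax}, together with the second Segre set of Baouendi--Ebenfelt--Rothschild \cite{BER96}.
\end{remark}

Section~\ref{s:trans} contains the proof of Theorem~\ref{t:trans}, and Section~\ref{s:hull} that of Theorem~\ref{t:hull}. In Section~\ref{s:low} we show that two immersions of a hull in the range of Theorem~\ref{t:rigid} have the same Ahlfors derivative. We finish the proofs of Theorem~\ref{t:rigid} and Corollary~\ref{c:dense} in Section~\ref{s:equal}. The last section gives examples and a question.

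\section{Algebraic relations among CR functions: Proof of Theorem~\ref{t:trans}}\label{s:trans}

From now on $M$ is locally embeddable as a hypersurface in $\C^{n+1}$. This is automatic when $M$ has a CR immersion into some $\C^k$, as one sees by composing with a linear projection. We shall use the following form of \emph{unique continuation}: a CR function on $M$ that vanishes on a nonempty open set vanishes identically. It follows from the Lewy extension theorem and boundary uniqueness for holomorphic functions; see \cite{BER99}.

Consequently, a nonzero CR function has a nowhere dense zero set. For a CR map $H$, the variety $Z(H)$ is therefore irreducible, and it does not change if we replace $M$ by a connected open subset. Moreover, the preimage under $H$ of a proper subvariety of $Z(H)$ is nowhere dense.

\subsection{K\"ahler differentials}
For a field $E\supset\C$, let $\Omega_E$ be the $E$-vector space of K\"ahler differentials over $\C$. It is generated by symbols $da$, $a\in E$, subject only to $\C$-linearity and the Leibniz rule. If $(t_i)$ is a transcendence basis of $E$ over $\C$, then $(dt_i)$ is a basis of $\Omega_E$ \cite[Chapter~16]{Ei}. Hence the transcendence degree $\td(a)$ of a subset $a\subset E$ is the dimension of the span of its differentials, and an embedding of fields induces an injection of differentials.

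A $\C$-derivation $D$ of $E$ defines a contraction and a Lie derivative \cite{Ax}:
\[
\iota_D(a\,db)=a\,Db,\qquad \Lie_D(a\,db)=Da\,db+a\,d(Db).
\]
Both are additive in $D$. For $c\in E$ and $\nu\in\Omega_E$, one checks on generators that
\begin{equation}\label{e:lie}
\Lie_{cD}\nu=c\Lie_D\nu+(\iota_D\nu)\,dc,\qquad
\iota_{D'}\Lie_D\nu=D(\iota_{D'}\nu)-\iota_{[D,D']}\nu .
\end{equation}

\subsection{The formal inequality}
Fix $p\in M$. Realize $M$ near $p$ as a hypersurface in $\C^n\times\C$, with $p=0$, of the form
\[
\im w=\|z\|^2+\text{terms of weight}\geq3,
\]
where $z$ has weight one and $w$ has weight two. Let $\mathcal O$ be the ring of Taylor series at $p$ of smooth complex functions on $M$. Write $\chi$ and $\tau$ for the series of $\bar z$ and $\bar w$. We have two systems of formal coordinates,
\[
\mathcal O=\C[[z,w,\chi]]=\C[[z,\chi,\tau]],
\]
and they are related by
\begin{equation}\label{e:Q}
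w=Q(z,\chi,\tau)=\tau+2i\,z\cdot\chi+\text{terms of weight}\geq3 .
\end{equation}
Let $\Lb_j=\partial/\partial\chi_j$ in the first system and $L_j=\partial/\partial z_j$ in the second. These are the Taylor expansions of frames of $T^{0,1}M$ and $T^{1,0}M$. So the series of a CR function lies in $\C[[z,w]]$, and that of its conjugate lies in $\C[[\chi,\tau]]$.

Let $\M$, $\K$, and $\Kb$ be the fraction fields of $\mathcal O$, $\C[[z,w]]$, and $\C[[\chi,\tau]]$. The common kernel of $L_1,\dots,L_n$ in $\M$ is $\Kb$. To see this, embed $\M$ in the field $\Kb((z_1))\cdots((z_n))$ of iterated Laurent series.

\begin{proposition}\label{p:formal}
For finite sets $a\subset\K$ and $b\subset\Kb$, we have
\[
\td(a\cup b)\geq\td(a)+\td(b)-1 .
\]
\end{proposition}

\begin{proof}
Let $\Omega'$ and $\Omega''$ be the $\M$-subspaces of $\Omega_\M$ spanned by $d\K$ and by $d\Kb$. It suffices to prove that $\dim(\Omega'\cap\Omega'')\leq1$.

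Let $\D$ be the $\M$-span of the coordinate derivations of $\mathcal O$. By the chain rule it is the same for both coordinate systems. It has dimension $2n+1$ and is closed under brackets. Put
\[
\Omega_0=\{\nu\in\Omega_\M:\iota_D\nu=0\text{ for all }D\in\D\},\qquad
\Lambda=\Omega'\cap\Omega''\cap\Omega_0 .
\]
The contractions with the $\Lb_j$ vanish on $\Omega'$, and those with the $L_j$ vanish on $\Omega''$. These are $2n$ independent elements of $\D$, so $\Lambda$ has codimension at most one in $\Omega'\cap\Omega''$. We shall show that $\Lambda=0$.

\emph{Step 1: $\Lambda$ is invariant under each $\Lie_{L_j}$.} By \eqref{e:lie}, the space $\Omega_0$ is invariant under $\Lie_D$ for all $D\in\D$, and $\Lie_D\nu$ is $\M$-linear in $D$ when $\nu\in\Omega_0$. The coordinate derivations of the system $(z,w,\chi)$ map $\K$ into itself, so their Lie derivatives preserve $\Omega'$. Since they span $\D$, the space $\Omega'\cap\Omega_0$ is invariant under $\Lie_D$ for every $D\in\D$. Finally, $\Lie_{L_j}$ preserves $\Omega''$ because $L_j$ annihilates $\Kb$.

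\emph{Step 2: $\Lambda$ is spanned by elements of $\Omega_{\Kb}$.} Let $(t_i)$ be a transcendence basis of $\Kb$. Each element of $\Omega''$ is uniquely a finite sum $\nu=\sum c_i\,dt_i$ with $c_i\in\M$, and
\[
\Lie_{L_j}\nu=\sum(L_jc_i)\,dt_i .
\]
Call $\{i:c_i\neq0\}$ the support of $\nu$. By induction on the size of the support, $\Lambda$ is spanned by those of its nonzero elements whose support is minimal under inclusion. Scale such an element $\nu$ so that one coefficient equals $1$. Then $\Lie_{L_j}\nu\in\Lambda$ has strictly smaller support, and so it is zero. Thus all the $c_i$ are annihilated by all the $L_j$, and they belong to $\Kb$.

\emph{Step 3: two points on one Segre variety.} Let $\M'$ be the fraction field of $\C[[z,z',\chi,\tau]]$, where $z'$ is a second copy of $z$. Let $j_1\colon\M\to\M'$ be the inclusion, and let $j_2$ be the embedding that replaces $z$ by $z'$ and fixes $\chi$ and $\tau$. Consider the substitution
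\[
\sigma\colon\C[[z,w,z',w']]\to\C[[z,z',\chi,\tau]],\qquad
w\mapsto Q(z,\chi,\tau),\quad w'\mapsto Q(z',\chi,\tau).
\]
By \eqref{e:Q}, its Jacobian determinant with respect to $(z,z',\chi_1,\tau)$ is $\pm2i(z_1-z_1')$ plus terms of higher weight, and hence is not zero. The chain rule then shows that $\ker\sigma$ is closed under partial differentiation. As it contains no unit, it is zero. Since $\C[[z,w]]\otimes_\C\C[[z',w']]$ injects into $\C[[z,w,z',w']]$, the fields $j_1(\K)$ and $j_2(\K)$ are algebraically independent over $\C$. Therefore, in $\Omega_{\M'}$,
\[
\M'j_1(\Omega')\cap\M'j_2(\Omega')=0 .
\]
On the other hand, $j_1$ and $j_2$ agree on $\Kb$, so Step 2 gives $\M'j_1(\Lambda)=\M'j_2(\Lambda)$. As $\Lambda\subset\Omega'$, this space lies in the intersection above. Hence $j_1(\Lambda)=0$, and so $\Lambda=0$.
\end{proof}

\subsection{From Taylor series to functions}
A nonzero CR function can be flat at a point, that is, have zero Taylor series there. We therefore need to choose $p$ with some care.

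\begin{proposition}\label{p:flat}
Let $V$ be a finite-dimensional space of CR functions on $M$. The set of points at which some nonzero element of $V$ is flat is closed and nowhere dense.
\end{proposition}

\begin{proof}
The set is closed because the unit sphere of $V$ is compact. Suppose that it contains a coordinate ball $U$. For $x\in U$, let $V_x^r\neq0$ be the space of elements of $V$ whose $r$-jet at $x$ vanishes. Choose $x_0\in U$ and $r$ for which $\dim V_{x_0}^r$ is least. By semicontinuity, for $x$ near $x_0$ the spaces $V_x^r$ have this same dimension, and $V_x^r=V_x^{r+1}$. They form a smooth subbundle of the trivial bundle with fiber $V$.

Let $x\mapsto e_x$ be a smooth section of this subbundle. Differentiating the identities $(\partial^\alpha e_x)(x)=0$, $|\alpha|\leq r$, and using $e_x\in V_x^{r+1}$, we find that $\partial e_x/\partial x_i\in V_x^r$ for all $i$. Thus $V_x^r$ is constant near $x_0$. Its elements vanish near $x_0$, which contradicts unique continuation.
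\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:trans}]
Let $U$ be a nonempty open set with $H(U)\subset S$. For each $d$, apply Proposition~\ref{p:flat} to the space of functions $P(H)$, where $P$ is a holomorphic polynomial of degree at most $d$. By Baire's theorem, there is a point $p\in U$ at which no nonzero function $P(H)$ is flat. Let $a\subset\K$ and $b\subset\Kb$ be the Taylor series at $p$ of the components of $H$ and $\overline H$. Then $\td(a)=\td(b)=\dim_\C Z(H)$.

Put $\delta=\dim_{\mathbb R}S$. Any $\delta+1$ of the real coordinates of $\C^k$ satisfy a nontrivial polynomial relation on $S$ \cite[Section~2.8]{BCR}. The same relation holds among the Taylor series of the corresponding real and imaginary parts of $H$. Hence $\td(a\cup b)\leq\delta$, and Proposition~\ref{p:formal} gives $\delta\geq2\dim_\C Z(H)-1$.
\end{proof}

\section{The algebraic hull: Proof of Theorem~\ref{t:hull}}\label{s:hull}

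We shall apply Theorem~\ref{t:trans} in the following form.

\begin{proposition}\label{p:prop}
Let $H\colon M\to\C^k$ be a CR map and $U\subset M$ a nonempty open set. Suppose that $H(U)$ lies in a connected semialgebraic real-analytic manifold $\Sigma$ of real dimension $2\dim_\C Z(H)-1$. Then every semialgebraic real-analytic function on $\Sigma$ that vanishes on $H(U)$ vanishes identically.
\end{proposition}

\begin{proof}
Otherwise its zero set would be a semialgebraic set that contains $H(U)$ and has smaller dimension than $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hull}]
Put $H=(F,G)$, and let $p\in M$ be such that $Z$ is smooth at $H(p)$. Such points form a dense open set.

Let $\theta$ be a contact form on $M$ and $\Theta$ the standard one on $\Sp^{2N+1}$. Then $F^*\Theta=\lambda\theta$ for a function $\lambda$, and $F^*d\Theta=\lambda\,d\theta$ on the contact distribution. As $F$ is an immersion and the sphere is strictly pseudoconvex, $\lambda$ has no zeros. It follows that the function $\rho=\|\pi\|^2-1$ on $Z$ has nonzero differential at $H(p)$. The same holds for $\rho'=\|\pi'\|^2-1$.

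Let $\Sigma$ be a small connected semialgebraic neighborhood of $H(p)$ in the hypersurface $\{\rho=0\}$. It contains the image of a neighborhood of $p$, and $\rho'$ vanishes on this image. By Proposition~\ref{p:prop}, $\rho'$ vanishes on $\Sigma$. Thus $\rho'=q\rho$ near $H(p)$, where $q$ is real-analytic and has no zeros. Comparing the Levi forms of the two defining functions, we obtain
\[
\|d\pi'(\xi)\|^2=q\,\|d\pi(\xi)\|^2,\qquad\xi\in T^{1,0}\Sigma .
\]
The pair $(\pi,\pi')$ is the inclusion of $Z$, so for $\xi\neq0$ at least one side is nonzero. Hence both sides are positive, $q>0$, and $\Sigma$ is strictly pseudoconvex. At points of $\Sigma$, the kernel of $d\pi$ lies in $\ker\partial\rho=T^{1,0}\Sigma$, and so it is trivial. The same applies to $d\pi'$. This proves (i).

In particular, $\pi$ and $\pi'$ are generically finite on the irreducible variety $Z$. The Zariski closures of their images are $Z(F)$ and $Z(G)$, and (ii) follows.
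\end{proof}

The same argument applies to other algebraic targets.

\begin{proposition}\label{p:transfer}
Let $M'\subset\C^{N+1}$ be a nonsingular real algebraic hypersurface, and let $F\colon M\to M'$ be a CR map with $Z(F)=\C^{N+1}$. Let $S\subset\C^k$ be a real algebraic set that contains no germ of a complex curve, and let $G\colon M\to S$ be a CR map. Then near each point of a dense open subset of $M$ we have $G=R\circ F$, where $R$ is an algebraic holomorphic map that sends an open piece of $M'$ into $S$.
\end{proposition}

\begin{proof}
Put $H=(F,G)$ and $Z=Z(H)$, with projections $\pi$ and $\pi'$ as before. The map $\pi\colon Z\to\C^{N+1}$ is dominant. So, outside a proper subvariety, $Z$ is smooth and $\pi$ is a submersion. Take $p$ such that $H(p)$ lies outside this subvariety. Near $H(p)$, the set $\Sigma=\pi^{-1}(M')$ is a real hypersurface of $Z$. Applying Proposition~\ref{p:prop} to the equations of $S$, we get $\pi'(\Sigma)\subset S$ near $H(p)$.

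The fiber of $\pi$ through $H(p)$ is a complex manifold contained in $\Sigma$, and $\pi'$ embeds it in $S$. Hence it has dimension zero. Thus $\pi$ is biholomorphic near $H(p)$, and we take $R=\pi'\circ\pi^{-1}$.
\end{proof}

\section{The Ahlfors derivative in low codimension}\label{s:low}

By Theorem~\ref{t:hull}, it now suffices to study real-analytic sources. In this section, $\Sigma\subset\C^{m+1}$ is a real-analytic strictly pseudoconvex hypersurface with $m\geq2$. The maps $F$ and $G$ are holomorphic immersions, defined near $\Sigma$, that send $\Sigma$ into $\Sp^{2N+1}$ and $\Sp^{2N'+1}$. As in the last section,
\begin{equation}\label{e:q}
\|G\|^2-1=q\,(\|F\|^2-1)
\end{equation}
near $\Sigma$, where $q$ is positive and real-analytic. By \cite[Proposition~6.3]{LS} (see also \cite{RS}), the Hermitian form
\begin{equation}\label{e:A}
A:=\partial\bar\partial\log q\,\big|_{T^{1,0}\Sigma}
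\end{equation}
is equal to $\A(G)-\A(F)$. For the proof of Theorem~\ref{t:rigid}, one may take \eqref{e:A} as a definition.

\subsection{Restriction to a Segre variety}
Let $\C^{N+1,1}$ denote $\C^{N+2}$ with the Hermitian form $\langle\cdot,\cdot\rangle$ of signature $(N+1,1)$ whose last diagonal entry is $-1$. Put $f=(F,1)$ and $g=(G,1)$. Polarizing \eqref{e:q} gives
\begin{equation}\label{e:pol}
\langle g(x),g(y)\rangle=q(x,\bar y)\,\langle f(x),f(y)\rangle .
\end{equation}
The Segre variety $S_p=\{x:\langle f(x),f(p)\rangle=0\}$ of a point $p\in\Sigma$ is a germ of a complex hypersurface at $p$, with tangent space $T_p^{1,0}\Sigma$.

\begin{proposition}\label{p:segre}
There are holomorphic coordinates $z\in\C^m$ on $S_p$, centered at $p$, and holomorphic germs $\omega$ and $\omega'$ with values in $\C^{N-m}$ and $\C^{N'-m}$, both $O(\|z\|^2)$, such that
\begin{equation}\label{e:main}
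\|\omega'\|^2-\|\omega\|^2=\kappa\,\bigl(\|z\|^2+\|\omega\|^2\bigr).
\end{equation}
Here $\kappa(z,\bar z)$ is real-analytic, $\kappa(z,0)=\kappa(0,\bar z)=0$, and the part of $\kappa$ of bidegree $(1,1)$ is $A_p$.
\end{proposition}

\begin{proof}
Multiply $g$ by the holomorphic function $q(p,\bar p)^{1/2}/q(x,\bar p)$. This leaves $\partial\bar\partial\log q$ unchanged, and now \eqref{e:pol} holds with $q(x,\bar p)=q(p,\bar y)=1$.

The vector $f(p)$ is null, so $f(p)^\perp/\C f(p)$ is a positive definite Hermitian space of dimension $N$. For $x\in S_p$, let $\tilde f(x)$ be the class of $f(x)$ in this space. Then $\tilde f(p)=0$, and $\tilde f$ is an immersion at $p$ because $F$ is. In a suitable orthonormal basis, $\tilde f=(z,\omega)$, where $z$ is a coordinate system on $S_p$ and $\omega=O(\|z\|^2)$.

By \eqref{e:pol}, $g$ maps $S_p$ into $g(p)^\perp$. We define $\tilde g$ in the same way and obtain
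\[
\langle\tilde g(z),\tilde g(\zeta)\rangle=q(z,\bar\zeta)\,\langle\tilde f(z),\tilde f(\zeta)\rangle .
\]
Differentiating in $\bar\zeta_j$ at $\zeta=0$ gives $\langle\tilde g(z),\partial_j\tilde g(0)\rangle=z_j$. Hence the vectors $\partial_j\tilde g(0)$ are orthonormal. In an orthonormal basis that begins with them, $\tilde g=(z,\omega')$ with $\omega'=O(\|z\|^2)$. Now take $\kappa=q-1$.
\end{proof}

Write $\omega_k$ and $\omega'_k$ for the homogeneous parts of degree $k$, and $\kappa_{kl}$ for the part of $\kappa$ of bidegree $(k,l)$. The terms of bidegrees $(2,2)$, $(3,2)$, and $(3,3)$ in \eqref{e:main} are
\begin{align}
\|\omega_2'\|^2-\|\omega_2\|^2&=A_p\,\|z\|^2,\label{e:22}\\
\langle\omega_3',\omega_2'\rangle-\langle\omega_3,\omega_2\rangle&=\kappa_{21}\|z\|^2,\label{e:32}\\
\|\omega_3'\|^2-\|\omega_3\|^2&=\kappa_{22}\|z\|^2+A_p\,\|\omega_2\|^2.\label{e:33}
\end{align}
The maps $\omega_2$ and $\omega_2'$ represent the CR second fundamental forms, and \eqref{e:22} is the difference of the two Gauss equations used in \cite{W,EHZ}.

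\subsection{The Gauss equation}
In \cite{EHZ}, equation \eqref{e:22} is analyzed with Huang's lemma \cite{H99}, which bounds the total number of squares. We count the positive and the negative squares separately. By the eigenvalues of a real polynomial of bidegree $(2,2)$ we mean those of its Hermitian matrix of coefficients.

\begin{proposition}\label{p:sign}
Let $B\neq0$ be a Hermitian form on $\C^m$. Suppose that $B(z,\bar z)\|z\|^2$ has at most $m-1$ positive and at most $m-1$ negative eigenvalues. Then it has exactly $m-1$ of each sign. Moreover, there is a number $b>0$ such that the eigenvalues of $B$ lie in $\{b,0,-b\}$, and both $b$ and $-b$ occur.
\end{proposition}

\begin{proof}
After a unitary change of coordinates, $B=\sum b_i|z_i|^2$, and
\begin{equation}\label{e:diag}
B\,\|z\|^2=\sum_ib_i|z_i|^4+\sum_{i<j}(b_i+b_j)|z_iz_j|^2 .
\end{equation}
The positive eigenvalues thus correspond to the pairs $i\leq j$ with $b_i+b_j>0$. Let $b=\max|b_i|$, let $r$ and $s$ be the multiplicities of $b$ and $-b$, and put $t=m-r-s$. Replacing $B$ by $-B$ if necessary, we assume that $r\geq s$, so that $r\geq1$.

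The pairs in which one eigenvalue is $b$ and the other is not $-b$ have positive sum. There are $r(r+1)/2+rt$ of them, and by hypothesis this number is at most $m-1=r+s+t-1$. Hence
\[
r-1\leq\frac{r(r-1)}2+(r-1)t\leq s-1\leq r-1 ,
\]
where the first inequality holds for every integer $r\geq1$. So equality holds throughout. This means that $s=r$, and that the pairs just counted are exactly $m-1$ in number. No other pair can then have positive sum, so the remaining $t$ eigenvalues are nonpositive. Since $s=r$, the same argument applies to $-B$, and the proposition follows.
\end{proof}

\subsection{The critical codimension}
Proposition~\ref{p:sign} already gives $A=0$ when $N,N'\leq2m-2$. For the last codimension we need the equations of third order.

\begin{proposition}\label{p:vanish}
If $N,N'<2m$, then $A=0$ on $\Sigma$.
\end{proposition}

\begin{proof}
Suppose that $A_p\neq0$, and choose the coordinates so that $A_p=\sum a_i|z_i|^2$. By \eqref{e:22}, the polynomial $A_p\|z\|^2$ has at most $N'-m$ positive and at most $N-m$ negative eigenvalues. By Proposition~\ref{p:sign}, we have $N=N'=2m-1$, and the $a_i$ lie in $\{a,0,-a\}$ for some $a>0$, with both signs occurring.

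Let $\mathcal S$ be the span of the monomials $z_iz_j$ with $a_i+a_j\neq0$. It has dimension $2m-2$. By \eqref{e:diag} and the polarization of \eqref{e:22}, it is contained in the span of the components of $\omega_2$ and $\omega_2'$. These $2m-2$ components therefore form a basis of $\mathcal S$.

Put $\Phi_k=(\omega_k',\omega_k)$, with values in $\C^{2m-2}$, and let $[\cdot,\cdot]$ be the Hermitian form that is positive on the first $m-1$ coordinates and negative on the others. Polarizing \eqref{e:22}--\eqref{e:33}, we find that whenever $\langle z,\zeta\rangle=0$,
\begin{gather}
[\Phi_2(z),\Phi_2(\zeta)]=[\Phi_3(z),\Phi_2(\zeta)]=0,\label{e:orth}\\
[\Phi_3(z),\Phi_3(\zeta)]=A_p(z,\bar\zeta)\,\langle\omega_2(z),\omega_2(\zeta)\rangle.\label{e:third}
\end{gather}

Fix $z$ with all coordinates nonzero. We claim that the space
\[
E_z=\{v\in\C^{2m-2}:[\Phi_2(\zeta),v]=0\text{ for all }\zeta\perp z\}
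\]
is a line. The map $v\mapsto[\Phi_2(\cdot),v]$ is a conjugate linear bijection onto $\mathcal S$. It takes $E_z$ onto the space of elements of $\mathcal S$ that are divisible by $\sum\bar z_i\zeta_i$. Write such an element as
\[
\Bigl(\sum\bar z_i\zeta_i\Bigr)\Bigl(\sum c_i\bar z_i\zeta_i\Bigr).
\]
The coefficient of $\zeta_i\zeta_j$ in this product is a nonzero multiple of $c_i+c_j$. So the product lies in $\mathcal S$ exactly when $c_i+c_j=0$ for all $i\leq j$ with $a_i+a_j=0$. Since the $a_i$ lie in $\{a,0,-a\}$ and both signs occur, this says that $(c_i)$ is a multiple of $(a_i)$. The claim follows.

By \eqref{e:orth}, both $\Phi_2(z)$ and $\Phi_3(z)$ lie in $E_z$. Also $\Phi_2(z)\neq0$, because no monomial vanishes at $z$. Hence $\Phi_3(z)$ is a multiple of $\Phi_2(z)$. By \eqref{e:orth} again, the left side of \eqref{e:third} is zero whenever $z\perp\zeta$ and all coordinates of $z$ and $\zeta$ are nonzero. As $m\geq2$, the quadric $\{\langle z,\zeta\rangle=0\}$ in the variables $(z,\bar\zeta)$ is irreducible, and such pairs are dense in it. Therefore $\|z\|^2$ divides $A_p$ or $\|\omega_2\|^2$.

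The first case is impossible, since $A_p$ is indefinite. In the second case, $\|\omega_2\|^2=B\|z\|^2$ with $B\neq0$. This polynomial has $m-1$ positive eigenvalues and no negative ones, which contradicts Proposition~\ref{p:sign}.
\end{proof}

\begin{remark}
The Gauss equation alone cannot give Proposition~\ref{p:vanish}. The hypersurface $|u|^2=(1-|s|^2)(1-|t|^2)$ in $\C^3$ is mapped, near $p=(1,0,0)$, into the unit sphere of $\ell^2$ by
\[
F=(t,u,us,us^2,\dots)\quad\text{and}\quad G=(s,u,ut,ut^2,\dots).
\]
Here $\omega=(s^2,s^3,\dots)$ and $\omega'=(t^2,t^3,\dots)$. Each second fundamental form has a single nonzero component, and yet $A_p=|t|^2-|s|^2\neq0$.
\end{remark}

\section{Maps with equal Ahlfors derivatives: Proof of Theorem~\ref{t:rigid}}\label{s:equal}

We begin with a form of the standard characterization of CR pluriharmonic functions; cf.\ \cite{Lee}.

\begin{proposition}\label{p:closed}
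Let $\gamma$ be a complex $1$-form on a strictly pseudoconvex CR manifold of dimension at least five. Suppose that $\gamma$ annihilates the $(0,1)$-vectors and that $d\gamma$ vanishes on the contact distribution. Then locally $\gamma=dk$ for a CR function $k$.
\end{proposition}

\begin{proof}
We have $d\gamma=\theta\wedge\beta$ for a contact form $\theta$ and a $1$-form $\beta$. Differentiating gives $d\theta\wedge\beta=0$ on $\ker\theta$. There $d\theta$ is symplectic and the rank is at least four, so $\beta$ vanishes on $\ker\theta$. Thus $d\gamma=0$, and a local primitive of $\gamma$ is CR.
\end{proof}

The rank estimate in the next proof is a local version of one of D'Angelo and Lebl \cite{DL}.

\begin{proposition}\label{p:equal}
In the setting of Section~\ref{s:low}, suppose that $A=0$ on $\Sigma$ and that $N\leq N'<2m$. Then, near any point of $\Sigma$, we have $G=\phi\circ F$ for a totally geodesic embedding $\phi$.
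\end{proposition}

\begin{proof}
Put $\rho=\|F\|^2-1$, and let $\gamma$ be the pullback of $\partial\log q$ to $\Sigma$. By Proposition~\ref{p:closed}, locally $\gamma=dk$. The CR function $k$ is real-analytic, so it extends holomorphically. After adding a constant, $\log q=k+\bar k$ on $\Sigma$.

Write $\log q-k-\bar k=b\rho$. Applying $\partial$ and pulling back to $\Sigma$, we see that $b\,\partial\rho$ pulls back to zero. Hence $b=0$ on $\Sigma$. With $h=e^k$, it follows that
\[
P:=\langle g,g\rangle-\langle hf,hf\rangle=(q-|h|^2)\rho
\]
is divisible by $\rho^3$.

We claim that $P=0$. Define the rank of a real-analytic germ to be the rank of its matrix of Taylor coefficients, with rows indexed by holomorphic and columns by antiholomorphic monomials. At every point and in all holomorphic coordinates, $P$ has rank at most $N+N'+4\leq4m+2$.

If $P\neq0$, then $P=c\rho^l$ with $l\geq3$, where $c$ does not vanish identically on $\Sigma$. At a point of $\Sigma$ where $c\neq0$, choose coordinates $(z,w)$ in which $\rho=\|z\|^2-\im w$ up to terms of weight at least three. As $\delta\to0$, the Taylor coefficients of $\delta^{-2l}P(\delta z,\delta^2w)$ converge to those of
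\[
c(0)\,(\|z\|^2-\im w)^l .
\]
Dilations preserve the rank, and the rank cannot increase in the limit. Now $\|z\|^2-\im w$ is a nondegenerate Hermitian form in the $m+2$ quantities $1,z,w$. Its $l$th power is therefore a nondegenerate Hermitian form in the monomials in $(z,w)$ of degree at most $l$. Thus
\[
4m+2\geq\binom{m+1+l}{l}\geq\binom{m+4}{3},
\]
which is false. This proves the claim.

By polarization, the vectors $g(x)$ have the same mutual inner products as the vectors $h(x)f(x)$. Since $\rho$ changes sign, the span of each family contains a vector of negative square. Each span is therefore nondegenerate and has a positive definite orthogonal complement. It follows that $h(x)f(x)\mapsto g(x)$ defines a linear isometry between the spans. As $N\leq N'$, it extends to an isometric embedding $\C^{N+1,1}\to\C^{N'+1,1}$. The induced map on null lines is the required $\phi$.
\end{proof}

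We recall two facts about a nonconstant holomorphic map that is defined near a point of $\Sp^{2N+1}$, $N\geq1$, and sends this sphere into $\Sp^{2N'+1}$. It is rational by Forstneri\v c \cite{Fo89}, with no poles on the closed ball by Cima--Suffridge \cite{CS}. If $N'=N$, it is an automorphism by the Poincar\'e--Alexander theorem \cite{Al}.

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
Let $\Sigma$, $\pi$, and $\pi'$ be as in Theorem~\ref{t:hull}, so that $\Sigma$ has CR dimension $m=m(F)$. If $m\geq2$, we apply Propositions~\ref{p:vanish} and~\ref{p:equal} to $\pi$ and $\pi'$, in local coordinates on $Z$. They give $\pi'=\phi\circ\pi$ near a point of $(F,G)(M)$, with $\phi$ totally geodesic. If $m=1$, then $N=N'=1$, and the same conclusion follows from the Poincar\'e--Alexander theorem applied to $\pi'\circ\pi^{-1}$.

Hence $G=\phi\circ F$ on a nonempty open subset of $M$. By unique continuation, this holds on all of $M$.
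\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:dense}]
By Proposition~\ref{p:transfer}, we have $G=R\circ F$ on an open set, where $R$ is a nonconstant local holomorphic map between the spheres. Then $R$ is a rational sphere map, and $G=R\circ F$ on $M$ by unique continuation. Conversely, let $R$ be a nonconstant rational sphere map. Then
\[
\|R(u)\|^2-1=q(u)(\|u\|^2-1),
\]
where $q$ is a real rational function that is positive on the sphere by the Hopf lemma. Comparing Levi forms shows that $R$ is an immersion along the sphere. This proves (i). Since $m(F)=N$, part (ii) follows from Theorems~\ref{t:rigid} and~\ref{t:hull}(ii).

For (iii), the chain rule of \cite[Theorem~1.2]{LS} gives $\A(G)-\A(F)=F^*\A(R)$. Here $\A(R)$ is the restriction of $\partial\bar\partial\log q$ to $T^{1,0}\Sp^{2N+1}$. It is nonnegative by \eqref{e:22}, applied to the identity map and $R$. By \cite[Corollaries~1.3 and~4.3]{LS}, it vanishes identically if and only if $R$ is totally geodesic. It remains to show that $F^*\A(R)=0$ implies $\A(R)=0$.

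Apply Proposition~\ref{p:closed} to $F^*\partial\log q$. On a small connected open subset of $M$, we obtain a CR function $h$ with $|h|^2=q\circ F$. The map $(F,h)$ takes its values in the real algebraic set
\[
\{(u,v):\|u\|=1,\ |v|^2=q(u)\},
\]
which contains no complex curve. By Proposition~\ref{p:transfer}, on a smaller open set $U$ we have $(F,h)=(R_0,R_1)\circ F$, where $(R_0,R_1)$ is algebraic and sends a piece of the sphere into this set. By Proposition~\ref{p:prop}, $R_0$ is the identity. So $q=|R_1|^2$ on a connected piece of the sphere containing $F(U)$.

Write $q/|R_1|^2=1+b\,(\|u\|^2-1)$, where $b$ is real-analytic and semialgebraic. On this piece of the sphere, $\A(R)$ is $b$ times the Levi form. Thus $b$ vanishes on $F(U)$, and hence on the whole piece by Proposition~\ref{p:prop}. By analyticity, $\A(R)=0$.
\end{proof}

\section{Examples and a question}

\begin{example}\label{x:sharp}
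Let $m\geq n\geq1$ and $d=m-n$. Choose real numbers $\lambda_1,\dots,\lambda_d$ that are linearly independent over $\mathbb Q$. For small $\varepsilon>0$ and $z\in\C^{n+1}$, put
\[
F(z)=(z,\varepsilon e^{\lambda_1z_1},\dots,\varepsilon e^{\lambda_dz_1}),\qquad M=\{\|F\|=1\}.
\]
Then $M$ is compact and strongly convex. The components of $F$ are algebraically independent, so $m(F)=m$. By Corollary~\ref{c:dense}, $F$ is rigid however large $d$ is, and no open piece of $M$ has a CR immersion into a sphere of dimension less than $2m+1$.

The Whitney map
\[
\mathcal W(u)=(u_1,\dots,u_m,\,u_{m+1}u_1,\dots,u_{m+1}u_m,\,u_{m+1}^2)
\]
sends $\Sp^{2m+1}$ into $\Sp^{4m+1}$. The image of $\mathcal W\circ F$ lies in no affine hyperplane, so this immersion is not equivalent to $(F,0)$. Thus Theorem~\ref{t:rigid} fails for $N'=2m(F)$.
\end{example}

\begin{example}
The hypothesis of Corollary~\ref{c:dense} is generic. Consider the maps $F=(z,\varphi(z))$, where $\varphi$ ranges over the Fr\'echet space of holomorphic maps from $\{\|z\|<2\}$ to $\C^d$. The maps $\varphi$ for which $F$ satisfies a nontrivial polynomial relation of at most a given degree form a closed set. This set has empty interior, since it contains no sum of a polynomial map and $(\varepsilon e^{\lambda_jz_1})_j$ with $\varepsilon\neq0$. Hence, for a residual set of $\varphi$, the restriction of $F$ to any connected smooth piece of the hypersurface $\{\|F\|=1\}$ is rigid.
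\end{example}

\begin{example}
In Theorem~\ref{t:hull}, one cannot replace ``algebraic'' by ``rational''. Let
\[
M=\{(z,w)\in\C^2:|z|^4+\sqrt2\,|zw|^2+|w|^4=1\},
\]
and consider
\[
F=(z^2,\,2^{1/4}zw,\,w^2),\qquad G=(z^4,\,2^{3/4}zw,\,w^4).
\]
Both are CR immersions of $M$ into $\Sp^5$, because
\[
\|G\|^2-1=\bigl(1-\sqrt2\,|zw|^2+|z|^4+|w|^4\bigr)\bigl(\|F\|^2-1\bigr).
\]
Up to scaling, this identity is one of the exceptional factorizations of quadrinomials in \cite{FS}. The map $G$ is invariant under $(z,w)\mapsto(iz,-iw)$ and $F$ is not, so $F$ is not a rational function of $G$. In particular, the two immersions are inequivalent.

The hypersurface $M$ is not locally spherical. Otherwise, being compact and simply connected, it would bound a domain biholomorphic to the ball. By H.~Cartan's theorem on circular domains, the quartic would then be the square of a Hermitian form, which it is not. So rigidity can fail at $N=2n=2$ for a nonspherical source.
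\end{example}

\begin{example}
For small $\varepsilon>0$, let $M$ be the component of
\[
\{z\in\C^{n+1}:\|z\|^2-\varepsilon^2|e^{z_1}|^2=1\}
\]
that is close to the unit sphere. It is compact, strongly convex, and real-analytic. We claim that every CR map $G$ from a connected open subset of $M$ into a real algebraic set $S$ without complex curves is constant. This covers all spheres and all strictly pseudoconvex real algebraic hypersurfaces.

Indeed, $F=(z,\varepsilon e^{z_1})$ has Zariski dense image and sends $M$ into the hyperquadric $M'=\{\|z\|^2-|t|^2=1\}$. By Proposition~\ref{p:transfer}, $G=R\circ F$ on an open set, where $R$ sends a piece of $M'$ into $S$. The Levi form of $M'$ is indefinite, so its null vectors span $T^{1,0}M'$. Each null vector is tangent to a complex line in $M'$, on which $R$ must be constant. Thus $dR$ vanishes on the contact distribution of $M'$, and $R$ is constant. The claim follows by unique continuation.

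The existence of real-analytic hypersurfaces that embed in no sphere is due to Forstneri\v c \cite{Fo86}, and explicit examples were given by Zaitsev \cite{Z08}.
\end{example}

Theorem~\ref{t:hull} reduces the study of nonrigid immersions to algebraic sources, and Theorem~\ref{t:rigid} locates the first dimension in which they occur. We do not classify them there.

\begin{question}
Let $\Sigma$ be a connected strictly pseudoconvex real algebraic hypersurface of CR dimension $m\geq2$ with two inequivalent CR immersions into $\Sp^{4m+1}$. Must $\Sigma$ be locally spherical?
\end{question}

\end{document}
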